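\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Dense range of the M\o ller wave operator]{Dense Range of the Nonlinear M\o ller Wave Operator for Einstein Vacuum Equations with Spatial Dimension $n\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the range of the nonlinear M\o ller wave operator for Einstein vacuum equations with spatial dimension $n\geq4$, without smallness or symmetry. We prove that the radiation fields of asymptotically flat solutions which are causally geodesically complete in both time directions are dense in $\dot H^{s_0}\cap\dot H^{s_1}$ for all $s_1\geq s_0>\frac n2-1$. This includes the scale critical space. For even $n$, every wave form on a bounded interval of retarded time, however strong, is emitted exactly by such a solution. In both statements the metric can be taken uniformly close to the Minkowski metric.
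\end{abstract}

\maketitle

\section{Introduction}

Let $m$ be the Minkowski metric on $\R^{1+n}_{t,x}$ and let $g=m+h$. We ask which gravitational waves can be emitted by a solution of the Einstein vacuum equations
\begin{equation}\label{einstein}
R_{\mu\nu}=0
\end{equation}
that has no singularity in its future or in its past.

We work in the harmonic gauge of Y. Choquet-Bruhat \cite{CB}. Put $C_\mu=g^{ab}(\p_ah_{b\mu}-\frac12\p_\mu h_{ab})$. The expression $-2R_{\mu\nu}+\nabla_\mu C_\nu+\nabla_\nu C_\mu$ has the form
\begin{equation}\label{reduced}
P(h)=\p_a(g^{ab}\p_bh)-Q(h)(\p h,\p h),
\end{equation}
where $Q(h)$ is a quadratic form depending smoothly on $h$. So $P(h)=0$ and $C=0$ imply \eqref{einstein}. Small asymptotically flat data have complete developments. For $n=3$ this is the theorem of D. Christodoulou and S. Klainerman \cite{CK}, proved in harmonic gauge by H. Lindblad and I. Rodnianski \cite{LR} and recently extended to borderline decay by D. Shen \cite{Sh}. For $n\geq4$ see \cite{CCL}.

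The waves emitted by a solution are recorded by its radiation field, in the sense of F. G. Friedlander \cite{Fr}. Write $r=|x|$, $\omega=x/r\in\Sp=\Sp^{n-1}$, $u=t-r$ and $\alpha=\frac{n-1}2$. The radiation field is the profile $F$ in $h\sim r^{-\alpha}F(u,\omega)$ as $r\to\infty$, and the M\o ller wave operator sends a solution to $F$. For the linear wave equation this operator is onto; it is the translation representation of Lax and Phillips \cite{LP}. The starting point of this paper is the following local version for \eqref{einstein}, which we quote but do not use.

\begin{theorem}[F. Wang \cite{Wa}]
For $n\geq4$ the M\o ller wave operator is continuous and open on small Cauchy data in weighted b-Sobolev spaces. In particular, every small radiation field that satisfies the harmonic gauge condition comes from a global solution of \eqref{einstein}.
\end{theorem}

In dimension $n=3$, solutions with prescribed scattering data have been constructed for model equations by Lindblad and Schlue \cite{LS}, and near spatial infinity by Kadar and Kehrberger \cite{KK}. For large data one does not expect completeness, since strong radiation from past null infinity can form trapped surfaces \cite{Ch}. The known large complete solutions lie in special regimes. Examples are those of Luk, Oh and Yang \cite{LOY} for the Einstein--scalar field system, their perturbations \cite{LO}, and the short pulses of \cite{MPY} for nonlinear wave equations. We show that the complete solutions nevertheless come arbitrarily close to every radiation field.

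Let $\cS$ be the space of smooth compactly supported functions $F$ on $\R\times\Sp$, valued in symmetric $n\times n$ matrices, with $\operatorname{tr}F=0$ and $F\omega=0$. We regard $F$ as a space-time tensor with zero time components. Put
$$\|F\|_s=\big\||D_u|^sF\big\|_{L^2(\R\times\Sp)}.$$
Up to a constant, this is the $\dot H^s\times\dot H^{s-1}$ norm of the Cauchy data of the free wave with radiation field $F$. The scale critical exponent is $s=n/2$.

Let $Z$ denote any of the translations $\p_a$, the rotations and boosts $\Omega_{ab}$, and the scaling field $S=t\p_t+r\p_r$. Let $p=\frac{2n}{n-1}$, and fix $\epsilon_0>0$ so small that for $|h|\leq\epsilon_0$ the light cones of $m+h$ are uniformly close to those of $m$.

\begin{definition}\label{def}
A \emph{dispersive solution with radiation field} $F\in\cS$ is a smooth $h$ on $\R^{1+n}$ with $|h|\leq\epsilon_0$ and $P(h)=0$, such that
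\begin{gather}
\sup_{t\in\R}\big(\|Z^Ih(t)\|_{L^p}+\|\p Z^Ih(t)\|_{L^2}\big)<\infty\quad\text{for all }I,\label{class}\\
\lim_{t\to+\infty}\big\|\p_ah-r^{-\alpha}(\p_au)\,\p_uF(t-r,\omega)\big\|_{L^2(\R^n)}=0 .\label{rad}
\end{gather}
\end{definition}

By Proposition \ref{prop.geom}, such an $h$ is determined by $F$. The metric $m+h$ solves \eqref{einstein}, is asymptotically flat, and is causally geodesically complete to the future and to the past. Our main theorem is the following.

\begin{theorem}\label{main}
Let $n\geq4$, $s_1\geq s_0>\frac n2-1$, $k\in\mathbb N$ and $\epsilon>0$. For every $F\in\cS$ there is $G\in\cS$ with
$$\sum_{l\leq k}\|\nabla_\omega^lG\|_s\leq\epsilon\qquad\text{for all }s\in[s_0,s_1],$$
such that $F+G$ is the radiation field of a dispersive solution $h$. Moreover $\|h\|_{C^k(\R^{1+n})}\leq\epsilon$. If $n$ is even and $u_1\in\R$ is given, then $G$ can be chosen to vanish for $u\leq u_1$.
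\end{theorem}

Thus the M\o ller wave operator, restricted to complete solutions, has dense range in $\dot H^{s_0}\cap\dot H^{s_1}$. Dispersive solutions also scatter as $t\to-\infty$, so after reversing time the gravitational scattering operator is densely defined. In these norms no open set of incoming radiation consists only of data that collapse. The last sentence of Theorem \ref{main} gives an exact statement.

\begin{theorem}\label{window}
Let $n\geq4$ be even. Every smooth trace-free symmetric tensor tangent to $\Sp$ on $[u_0,u_1]\times\Sp$, of any size, is the restriction of the radiation field of an asymptotically flat vacuum metric on $\R^{1+n}$ which is causally geodesically complete in both time directions. The metric can be chosen arbitrarily close to $m$ in $C^k(\R^{1+n})$.
\end{theorem}

With time reversed, this says that any incoming pulse can be made harmless by a precursor of arbitrarily small curvature. The effect is nonlinear. If $s_0<\frac n2<s_1$, the free wave of $G$ is uniformly small, so in linearized gravity $F+G$ produces a field as strong as that of $F$. To our knowledge, no density theorem for complete solutions among large data was known for \eqref{einstein}.

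The proof has two steps. For a function $f$ on $\Sp$ write $F^f(u,\omega)=F(u-f(\omega),\omega)$. First we choose $f$ at random, oscillating on an angular scale close to $1/K$. The wave with radiation field $F^f$ then misses its focus. Its energy is that of $F$, but it is spread over a region of size $K$, and we show that the Einstein equations can be solved globally. Second, we undo the delay $f$ with a gravitational lens. This is a wave of length $\Lambda\gg K$ and amplitude $1/\Lambda$. It shifts the arrival time of light by an amount independent of $\Lambda$, which can be prescribed, while its $\dot H^s$ norm is $O(\Lambda^{\frac n2-1-s})$.

Both steps have antecedents. Random phase plates are used in optics to smooth a focus \cite{Ka}. Randomization improves dispersive estimates, as in the work of Burq and Tzvetkov \cite{BT}, and angular randomization is used in \cite{BK}. The lens is an instance of the relation between soft gravitons and supertranslations \cite{SZ,KLPS}; see \cite{HIW} for the status of supertranslations when $n\geq4$. Its delay is the linearized light cone cut of \cite{KN}. The energy estimates use Klainerman's vector field method \cite{Kl,Ho}.

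We do not treat $n=3$, where the decay rates used below are not integrable and there are long range corrections. The perturbation $G$ is not small in the energy norm $s=1$. We also do not prove that some $F\in\cS$ lies outside the range, although \cite{Ch} makes this very plausible.

The paper is organized as follows. Section 2 fixes the vector fields and function spaces. In Section 3 we correct approximate solutions to exact ones and recover the gauge condition. Section 4 treats the random delay and Section 5 the lens. In Section 6 we prove Theorems \ref{main} and \ref{window}.

\section{Geometric Setting}

Throughout, $n\geq4$, $z=(t,x)$, $\varrho=1+|t|+r$ and $\Box=-\p_t^2+\Delta$. We write $\|\cdot\|_q$ for the $L^q(\R^n)$ norm of a function at a fixed time. Vector fields act on Cartesian components. We put
$$\beta=\frac{n-1}p=\frac{(n-1)^2}{2n}\geq\frac98 .$$

\subsection{Vector Fields}
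We write $\phi=O(\mu)$ if $|Z^I\phi|\lesssim\mu$ for all the $I$ that occur. In conic regions away from the light cone, $\p=O(\varrho^{-1})Z$. With $u_\pm=t\mp r$, in the region $r\geq1$, $\frac14\leq\pm t/r\leq4$ we have the standard identities
\begin{equation}\label{null}
\p_a=(\p_au_\pm)\p_t+O(\varrho^{-1})Z,\qquad u_\pm\p_t=O(1)Z .
\end{equation}

For $K\geq1$ let $\Gamma$ denote any of $\p_a$, $K^{-1}\Omega_{ab}$, $K^{-1}S$, and put $|\phi|_N=\sum_{|I|\leq N}|\Gamma^I\phi|$. The commutator $[\Gamma,\p]$ is a combination of translations and $[\Gamma,\Box]$ is a multiple of $\Box$, with bounded constant coefficients. Implicit constants never depend on $K$.

\begin{lemma}\label{KS}
For $2\leq q<\infty$ we have $|\phi(t,x)|\lesssim\la\varrho/K\ra^{-(n-1)/q}\,\||\phi|_n\|_q$.
\end{lemma}
\begin{proof}
For $\varrho\leq10K$ use the Sobolev inequality on a unit ball. Let $\varrho\geq10K$. If $r\leq|t|/2$, then $(\varrho/K)^{|I|}|\p^I\phi|\lesssim|\phi|_{|I|}$ on the ball of radius $\varrho/(10K)$ about $x$, and we use the Sobolev inequality on that ball. If $r\geq|t|/2$, we use it with the fields $\p_r$ and $K^{-1}\Omega_{ij}$, on the product of a radial interval of length $1$ and a spherical cap of radius $1/K$. This set has volume comparable to $(\varrho/K)^{n-1}$.
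\end{proof}

For $K=1$ we also use the classical Klainerman--Sobolev inequality \cite{Kl}:
\begin{equation}\label{KS1}
|\phi(t,x)|\lesssim\varrho^{-\alpha}\la|t|-r\ra^{-1/2}\||\phi|_n\|_2 .
\end{equation}

\subsection{Sobolev Spaces}
Let $\|\phi\|_\cM$ be the norm of multiplication by $\phi$ from $\dot H^{1/2}(\R^n)$ to $L^2(\R^n)$. By duality it is also the norm from $L^2$ to $\dot H^{-1/2}$. It is monotone in $|\phi|$. Since $\dot H^{1/2}\subset L^p$, we have $\|\phi\|_\cM\lesssim\|\phi\|_{2n}$. Define the following functions of time:
\begin{align*}
E_N(w)&=\sum_{|I|\leq N}\big(\|\p\Gamma^Iw\|_2+\|\Gamma^Iw\|_{\dot H^{1/2}}\big),\\
D_N(h)&=\sum_{|I|\leq N}\big(\|\Gamma^Ih\|_\infty+\|\p\Gamma^Ih\|_\infty+\|\p\Gamma^Ih\|_\cM\big).
\end{align*}
Lemma \ref{KS} and the inequality $\|\phi\|_{2n}\leq\|\phi\|_2^{1/n}\|\phi\|_\infty^{1-1/n}$ give
\begin{equation}\label{decay}
D_N(h)+\||\p h|_N\|_{2n}\lesssim\la t/K\ra^{-\beta}\big(\||h|_{N+n}\|_p+\||\p h|_{N+n}\|_2\big)\lesssim\la t/K\ra^{-\beta}E_{N+n}(h).
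\end{equation}
A \emph{source} is an expression $\mathsf f=f_0+\p_aJ^a$ together with this decomposition. We measure it by
$$Y_N(\mathsf f)=\sum_{|I|\leq N}\big(\|\Gamma^If_0\|_{L^2\cap\dot H^{-1/2}}+\|\Gamma^IJ\|_2+\|\p\Gamma^IJ\|_2\big).$$
Then $\Gamma^I\mathsf f$ is a source with $Y_0(\Gamma^I\mathsf f)\lesssim Y_{|I|}(\mathsf f)$.

For functions concentrated on thin shells we need a better bound on the $\cM$ norm.

\begin{lemma}\label{mult}
If $\|\phi\|_2+\|\phi\|_\infty\leq1$ and $\int_0^\infty\sup_\omega|\phi(r\omega)|^2dr\leq a^2\leq1$, then $\|\phi\|_\cM\lesssim a\log(2/a)$.
\end{lemma}
\begin{proof}
Let $\|\psi\|_{\dot H^{1/2}}\leq1$ and let $\psi_\nu$ be its part at dyadic frequency $\nu$. Integration in $r$ gives $r^{n-1}\int_\Sp|\psi_\nu(r\omega)|^2d\omega\leq2\|\psi_\nu\|_2\|\nabla\psi_\nu\|_2\lesssim1$, so $\|\phi\psi_\nu\|_2\lesssim a$. Also $\|\psi_\nu\|_2\lesssim\nu^{-1/2}$ and $\|\psi_\nu\|_\infty\lesssim\nu^\alpha$. Now sum $\min(a,\nu^{-1/2},\nu^\alpha)$ over $\nu$.
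\end{proof}

\subsection{Free Waves}
For $F\in C_c^\infty(\R\times\Sp)$ put
\begin{equation}\label{free}
W_F(t,x)=\int_\Sp a(t-x\cdot\theta,\theta)\,d\theta,\qquad a=(2\pi)^{-\alpha}(-\p_u)^\alpha F .
\end{equation}
For even $n$, $(-\p_u)^\alpha$ is the Weyl derivative, that is, convolution with a multiple of $(-u)_+^{-\alpha-1}$. The function $W_F$ is the solution of $\Box W=0$ with radiation field $F$. It satisfies \eqref{rad}, and $r^\alpha\p_tW_F(u+r,r\omega)\to\p_uF(u,\omega)$; see \cite{Fr,LP}. By Plancherel's theorem, $\|\p W_F(t)\|_{\dot H^{s-1}}=c_n\|F\|_s$. If $F\in\cS$, then $W_F$ is trace-free and divergence-free, so it satisfies the linearization of $C=0$.

Differentiating \eqref{free} and integrating by parts on $\Sp$ gives $ZW_F=W_{\hat ZF}$, where
\begin{equation}\label{hat}
\begin{gathered}
\hat\p_t=\p_u,\qquad\hat\p_i=-\omega_i\p_u,\qquad\hat\Omega_{ij}=\Omega_{ij},\\
\hat S=u\p_u-\alpha,\qquad\hat\Omega_{0i}=\nabla_i-\omega_i(u\p_u+\alpha).
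\end{gathered}
\end{equation}
Here $\nabla$ is the gradient on $\Sp$ and $\Omega_{0i}=t\p_i+x_i\p_t$. In particular $E_N(W_F)$ is bounded for every $N$.

\section{Energy Estimates}

\subsection{The Linear Equation}

\begin{lemma}\label{lin}
Let $g=m+h$, where $|h|\leq\epsilon_0$ and $\sup_t\|\p h\|_\infty+\int\|\p h\|_\infty dt\leq B$. Let $w$ be a finite energy solution of $\p_a(g^{ab}\p_bw)=\mathsf f$, and put $\pi=g^{0b}\p_bw-J^0$. Then for $t\leq T$,
$$E_0(w)(t)+\|\pi(t)\|_{\dot H^{-1/2}}\leq C(B)\Big(E_0(w)(T)+\|\pi(T)\|_{\dot H^{-1/2}}+\int_t^TY_0(\mathsf f)\,dt'\Big).$$
\end{lemma}
\begin{proof}
The bound for $\|\p w\|_2$ is the usual energy estimate. For the rest, write the equation as a first order system for $(w,\pi)$. Its inhomogeneous terms are $J^0/g^{00}$ and $f_0+\p_i(J^i-g^{i0}J^0/g^{00})$, whose norm in $\dot H^{1/2}\times\dot H^{-1/2}$ is at most $C(B)Y_0(\mathsf f)$. The homogeneous propagator is bounded on $\dot H^1\times L^2$ in both time directions, and it preserves $\int(w\pi'-w'\pi)\,dx$. By duality it is bounded on $L^2\times\dot H^{-1}$, and by interpolation on $\dot H^{1/2}\times\dot H^{-1/2}$. Duhamel's formula finishes the proof.
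\end{proof}

Let $\chi\in C_c^\infty(\R^{1+n})$ equal $1$ near $0$, and put $\chi_T(z)=\chi(z/T)$ and $\mathsf f_T=\chi_Tf_0+\p_a(\chi_TJ^a)$. The functions $\Gamma^I\chi_T$, $T\geq1$, are uniformly bounded multipliers of $\dot H^{\pm1/2}$. So $Y_N(\mathsf f_T)\lesssim Y_N(\mathsf f)$. If $\int Y_N(\mathsf f)\,dt<\infty$, we define $\Box^{-1}\mathsf f$ by Duhamel's formula from $t=+\infty$. It is the limit of the advanced solutions of $\Box v=\mathsf f_T$, and commuting those with $\Gamma^I$ gives
\begin{equation}\label{duh}
E_N(\Box^{-1}\mathsf f)(t)\lesssim\int_t^\infty Y_N(\mathsf f)\,dt' .
\end{equation}

\subsection{The Nonlinear Terms}
Write $P(h)=\Box h-\cN(h)$, where
$$\cN(h)=Q(h)(\p h,\p h)-\p_a\big((g^{ab}-m^{ab})\p_bh\big).$$
We regard $\cN(h)$ as a source with this decomposition. All product estimates reduce to the following four, which remain true if a bounded factor is inserted:
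\begin{equation}\label{model}
\begin{aligned}
\|\p h\,\p w\|_{L^2\cap\dot H^{-1/2}}&\lesssim D_0(h)\|\p w\|_2,&\qquad\|h\,\p w\|_2&\lesssim D_0(h)\|\p w\|_2,\\
\|w\,\p h\,\p h'\|_{L^2\cap\dot H^{-1/2}}&\lesssim D_0(h)D_0(h')\|w\|_{\dot H^{1/2}},&\|w\,\p h\|_2&\lesssim D_0(h)\|w\|_{\dot H^{1/2}}.
\end{aligned}
\end{equation}
The left column is used for $f_0$ and the right column for $J$. Suppose $|h|,|h'|\leq\epsilon_0$ and that $D_{N+1}(h)$ and $D_{N+1}(h')$ are bounded. Then the Leibniz rule gives
\begin{align}
Y_N(\cN(h))&\lesssim D_{N+1}(h)\,\||\p h|_{N+1}\|_2,\label{N1}\\
Y_N(\cN(h)-\cN(h'))&\lesssim\big(D_{N+1}(h)+D_{N+1}(h')\big)E_{N+1}(h-h').\label{N2}
\end{align}

\begin{proposition}\label{correct}
For $N\geq2n+6$ and $B>0$ there are $\delta,C>0$, independent of $K\geq1$, with the following property. Let $\bar h$ be smooth, with $|\bar h|\leq\epsilon_0/2$ and
$$\sup_tD_{N+1}(\bar h)+\int D_{N+1}(\bar h)\,dt\leq B,\qquad\int Y_N(P(\bar h))\,dt\leq\frac\delta K .$$
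Suppose that these quantities are also finite when $N$ is replaced by any larger integer. Then there is a smooth $w$ with $|w|\leq\epsilon_0/2$, $P(\bar h+w)=0$ and
$$E_N(w)(t)\leq C\int_t^\infty Y_N(P(\bar h))\,dt' .$$
Moreover $E_{N'}(w)$ is bounded for every $N'$.
\end{proposition}
\begin{proof}
Let $\mathsf f=P(\bar h)$. Solve $P(\bar h+w)-P(\bar h)=-\mathsf f_T$ backwards in time, with $w=0$ for large $t$. Put $h=\bar h+w$, $g=m+h$ and $\bar g=m+\bar h$. The equation is
\begin{equation}\label{diff}
\p_a(g^{ab}\p_bw)=-\mathsf f_T-\p_a\big((g^{ab}-\bar g^{ab})\p_b\bar h\big)+Q(h)(\p h,\p h)-Q(\bar h)(\p\bar h,\p\bar h).
\end{equation}
As a bootstrap assumption let $E_N(w)\leq c/K$, with $c$ so small that $|w|\leq\epsilon_0/2$. Put $N_1=[N/2]+2$, so that $N_1+n\leq N$. By \eqref{decay}, $D_{N_1}(w)$ is bounded and $\int D_{N_1}(w)\,dt\lesssim1$.

Commute \eqref{diff} with $\Gamma^I$, $|I|\leq N$. The commutator with the left side is the divergence of a sum of terms $\Gamma^{I_1}(g^{-1}-m^{-1})\,\p\Gamma^{I_2}w$, with $|I_1|+|I_2|\leq|I|$ and $|I_2|<|I|$. Consider any term of the resulting $f_0$, $J$ or $\p J$ that does not come from $\mathsf f_T$, and single out its factor of $w$ of highest order. This factor is $\Gamma^{I'}w$ or $\p\Gamma^{I'}w$ with $|I'|\leq N$. All other factors are controlled by $D_{N+1}(\bar h)$ or $D_{N_1}(w)$, and the term has one of the forms in \eqref{model}. Lemma \ref{lin} gives
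$$E_N(w)(t)\leq C(B)\int_t^\infty\Big(Y_N(\mathsf f)+\big(D_{N+1}(\bar h)+D_{N_1}(w)\big)E_N(w)\Big)dt' .$$
Gronwall's inequality gives the stated bound, which improves the bootstrap assumption if $\delta$ is small.

The same inequality holds at each order $N'>N$, with a constant independent of $T$, because $D_{[N'/2]+2}(w)$ is controlled by $E_{N'-1}(w)$. By induction all the norms $E_{N'}(w)$ are bounded uniformly in $T$. So $w$ exists for all time, and a subsequence converges in $C^\infty_{\rm loc}$ as $T\to\infty$.
\end{proof}

If $\bar h$ satisfies \eqref{class} and \eqref{rad}, then $\bar h+w$ is a dispersive solution with the same radiation field.

\subsection{The Harmonic Gauge Condition}

\begin{proposition}\label{prop.geom}
Let $h$ be a dispersive solution with radiation field $F\in\cS$.
\begin{enumerate}
\item[(i)] $E_N(h-W_F)\to0$ as $t\to+\infty$ for all $N$, and $r^\alpha\p_th(u+r,r\omega)\to\p_uF(u,\omega)$. As $t\to-\infty$, $h$ is asymptotic in energy norm to a free wave.
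\item[(ii)] No other dispersive solution has radiation field $F$.
\item[(iii)] $C=0$, so $g=m+h$ solves \eqref{einstein}.
\item[(iv)] $g$ is globally hyperbolic and causally geodesically complete in both time directions. For $r\geq2|t|+1$ we have $|\p^Ih|\lesssim r^{-\alpha-|I|}$, so the slices $\{t=\mathrm{const}\}$ are asymptotically flat of order $\alpha>\frac{n-2}2$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $K=1$. By \eqref{decay} and \eqref{N1}, $D_N(h)$ and $Y_N(\cN(h))$ are bounded by $C_N\la t\ra^{-\beta}$. Let $v=\Box^{-1}\cN(h)$. The free wave $h-v-W_F$ has energy tending to zero and lies in $L^p$, so it vanishes. Now (i) follows from \eqref{duh} and \eqref{KS1}, and from the convergence of the Duhamel integral at $t=-\infty$.

Lemma \ref{lin} with the flat metric shows that the momentum of $v$, which is $g^{0b}\p_bh+\p_tW_F$, tends to zero in $\dot H^{-1/2}$. Let $h'$ be a second solution with radiation field $F$. Then $w=h-h'$ solves \eqref{diff} with $\bar h=h'$ and $\mathsf f_T=0$. Its momentum is $g^{0b}\p_bh-g'^{0b}\p_bh'$, which tends to zero in $\dot H^{-1/2}$, and $E_0(w)\to0$. By \eqref{model} its source is bounded in $Y_0$ by a multiple of $\la t\ra^{-\beta}E_0(w)$. Lemma \ref{lin} and Gronwall's inequality give $w=0$.

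For (iii), the Bianchi identity gives $\nabla^a\nabla_aC_\mu+R_\mu{}^\nu C_\nu=0$. Moving one derivative in the terms $\p^2h\cdot C$, this becomes
$$\p_a(g^{ab}\p_bC)=\p\big(O(1)\,\p h\,C\big)+O(1)\,\p h\,\p C+O(1)\,\p h\,\p h\,C .$$
The source is bounded in $Y_0$ by a multiple of $D_1(h)E_0(C)$. Since $W_F$ satisfies the linearized gauge condition, $C$ is a linear combination of the $\p v$ plus $O(1)h\,\p h$. Hence $E_0(C)\to0$ as $t\to+\infty$.

In the momentum of $C$, replace $\p_t^2v$ by $\Delta v-\cN(h)$. What remains are spatial derivatives of $\p v$, which tend to zero in $\dot H^{-1/2}$, and terms bounded by $|h|_1|\p h|_1$. The latter tend to zero in $L^{2n/(n+1)}\subset\dot H^{-1/2}$, because $\||h|_1\|_{2n}\to0$. As before, $C=0$.

The slices $\{t=\mathrm{const}\}$ are Cauchy surfaces because $|h|\leq\epsilon_0$. Along a future directed causal geodesic we have $|\dot z|\lesssim\dot t$, so $|\frac d{dt}\log\dot t|\lesssim\|\p h(t)\|_\infty$. The right side is integrable, so $\dot t$ is bounded and the geodesic is complete. The last assertion follows from \eqref{class} and the Sobolev inequality on balls of radius $r/8$, since $n/p=\alpha$.
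\end{proof}

\section{Random Time Delay}

In this section we prove the following.

\begin{proposition}\label{delay}
There is $M=M(n)$ with the following property. Let $F=\p_u^MF_*$ with $F_*\in\cS$, and let $k\in\mathbb N$, $\epsilon>0$. Then there is a finite sum $f$ of spherical harmonics such that $F^f$ is the radiation field of a dispersive solution $h$ with $\|h\|_{C^k(\R^{1+n})}\leq\epsilon$.
\end{proposition}

Put $\gamma=\frac1{100}$ and $R=K^\eta$, where $\eta=\eta(n)>0$ will be small. Choose $M$ with $\eta(M-1)\geq100$. We write $X\lessapprox X'$ for $X\lesssim R^{C(n)}X'$. The implicit constants may depend on $F$ and on the number of derivatives, but the exponent $C(n)$ does not.

\subsection{The Free Wave}

\begin{lemma}\label{random}
Given $N$, for all large $K$ there is a finite sum $f$ of spherical harmonics such that $W=W_{F^f}$ satisfies
\begin{gather*}
E_N(W)\lesssim1,\qquad\int D_N(W)\,dt\lesssim K^{-\frac12+\gamma},\\
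\sup_t\||W|_N\|_\infty+\int\||W|_N\|_\infty\,dt\lesssim K^{-1+\gamma}.
\end{gather*}
\end{lemma}
\begin{proof}
\emph{Step 1: choice of $f$.} Let $\{\chi_j\}$ be a nonnegative partition of unity on $\Sp$, supported in caps of radius $R/K$ with bounded overlap, and with $|\nabla^l\chi_j|\lesssim(K/R)^l$. Let $\xi_j$ be independent random variables with a common density in $C_c^\infty((-1,1))$, and put
$$f=R\sum_j\xi_j\chi_j .$$
Then $|f|\leq R$, and $|\nabla^lf|\lesssim K^l$ for $l\geq1$. By \eqref{hat}, $\Gamma^IW=W_{F_I}$ with $F_I=\p_u^MB_I$. Here $B_I$ is supported in $|u-f(\omega)|\lesssim1$ and satisfies $|\p_u^i\nabla^lB_I|\lesssim K^l$. Therefore $E_{N'}(W)\lesssim1$ for each fixed $N'$. The amplitude of $\Gamma^IW$ in \eqref{free} is $\p_u^MA_I$, where
\begin{equation}\label{amp}
|\p_u^i\nabla^lA_I(u,\theta)|\lesssim K^l\la u-f(\theta)\ra^{-i}.
\end{equation}
The function $A_I(\cdot,\theta)$ depends only on those $\xi_j$ with $\theta\in\operatorname{supp}\chi_j$.

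The sets $\{\chi_j>c\}$ cover $\Sp$ for some $c=c(n)>0$. On such a set,
$$F^f=(-R\chi_j)^{-M}\p_{\xi_j}^M(F_*^f).$$
Integrating by parts in $\xi_j$ gives $|\p_u^i\nabla^l\mathbb EF^f|\lesssim K^lR^{-M}$. Since $\mathbb EF^f$ is supported in $|u|\leq2R$, we obtain
\begin{equation}\label{mean}
|\mathbb E\,\Gamma^IW|\lesssim R^{1-M}\leq K^{-100}.
\end{equation}

\emph{Step 2: a pointwise bound.} Fix $(t,x)$ and $|I|\leq N+1$. Put $x^\perp=x-(x\cdot\theta)\theta$ and $b=R(K+r^{1/2})$. For $c>0$ let
$$\Sigma_c=\{\theta\in\Sp:\ |x^\perp|\leq cb,\ |t-x\cdot\theta|\leq cR\}.$$
Insert into \eqref{free} a smooth function of $|x^\perp|/b$ that equals $1$ for $|x^\perp|\leq b$ and $0$ for $|x^\perp|\geq2b$. In the complementary part we integrate by parts $M$ times, using
$$\int\phi\,(\p_uA)(t-x\cdot\theta,\theta)\,d\theta=\int\big(\operatorname{div}(\phi X)A+\phi X\cdot\nabla A\big)(t-x\cdot\theta,\theta)\,d\theta,\qquad X=\frac{x^\perp}{|x^\perp|^2}.$$
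We have $|\nabla^lX|\lesssim|x^\perp|^{-1}(r/|x^\perp|)^l$. So by \eqref{amp} each step gains a factor $K/b+r/b^2\leq2/R$, and this part is at most $CR^{-M}$. By \eqref{amp} again, the directions with $|t-x\cdot\theta|\geq2R$ also contribute at most $CR^{-M}$.

Split what remains by the partition $\{\chi_j\}$. Up to an error $CK^{-100}$, we have $\Gamma^IW(t,x)=\sum_jX_j$ with $|X_j|\lesssim\int_{\Sigma_2}\chi_j$. The $X_j$ fall into a bounded number of families of independent variables, and
$$\sum_j\Big(\int_{\Sigma_2}\chi_j\Big)^2\lessapprox|\Sigma_2|\min(|\Sigma_2|,K^{1-n}).$$
By Hoeffding's inequality \cite{Hoe}, $\sum_j(X_j-\mathbb EX_j)$ exceeds $R$ times the square root of the left side with probability at most $Ce^{-cR^2}$. The mean is controlled by \eqref{mean}.

Let $T=K^{20}$, and apply this at the points of a $K^{-100}$-net in $\{|t|+r\leq T\}$. There are polynomially many such points, and $|\p\Gamma^IW|\lesssim1$. So for large $K$ there is a choice of the $\xi_j$ for which
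\begin{equation}\label{point}
|W|_{N+1}\lessapprox\Theta^{1/2}+K^{-100}\quad\text{on }\{|t|+r\leq T\},\qquad\Theta=\mu\min(\mu,K^{1-n}),
\end{equation}
where $\mu=\mu(t,r)=|\Sigma_3|$.

\emph{Step 3: the size of $\Theta$.} If $\vartheta$ is the angle between $\theta$ and $x$, the measure on $\Sp$ is proportional to $(\sin\vartheta)^{n-3}d\cos\vartheta$. Hence
$$\mu\lessapprox\la r\ra^{-1}\min(1,b/r)^{n-3},$$
and $\mu=0$ unless $|t|-3R\leq r\leq|t|+3R+3b$. For $r\leq K^2$ this gives $\mu\lessapprox K\la r\ra^{-2}$, and we use $\Theta\leq K^{-3}\mu$. For $r\geq K^2$ it gives $\mu\lessapprox r^{-3/2}$, and we use $\Theta\leq\mu^2$. In both cases
\begin{equation}\label{sup}
\Theta\lessapprox K^{-2}\la t\ra^{-2}.
\end{equation}

Next we claim that
\begin{equation}\label{shell}
\int_0^\infty\Theta\,dr\lessapprox(K+|t|)^{-3}.
\end{equation}
If $|t|\leq R^2K$, then $r\lesssim R^2K$ on the support of $\Theta$, and $\Theta\lessapprox K^{-3}\la r\ra^{-1}$. This proves the claim in that case.

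If $|t|\geq R^2K$, then $r$ is comparable to $|t|$ on the support, and $|\cos\vartheta|\geq\frac12$ on $\Sigma_3$. The set $\Sigma_3$ lies in a cap of radius $\lessapprox\vartheta_1$, where $\vartheta_1=K/|t|+|t|^{-1/2}$. For fixed $\omega$, a given $\theta$ belongs to $\Sigma_3$ only for $r$ in a set of length at most $CR$. So both $\mu$ and $\int\mu\,dr$ are $\lessapprox\vartheta_1^{n-1}$, and
$$\int\Theta\,dr\lessapprox\big(\vartheta_1\min(\vartheta_1,K^{-1})\big)^{n-1}\lesssim|t|^{1-n}.$$
This proves \eqref{shell}.

\emph{Step 4: conclusion.} By \eqref{point}, \eqref{sup}, \eqref{shell} and Lemma \ref{mult}, the restriction of $|W|_{N+1}$ to $\{|t|+r\leq T\}$ has $L^\infty$ norm $\lessapprox K^{-1}\la t\ra^{-1}$. The restriction of $|\p W|_N$ has $\cM$ norm $\lessapprox(K+|t|)^{-3/2}$. The time integrals of these bounds over $|t|\leq T$ are $\lessapprox K^{-1}$ and $\lessapprox K^{-1/2}$.

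On the complement, Lemma \ref{KS} bounds the $L^\infty$ norm of $|W|_{N+1}$ and the $L^{2n}$ norm of $|\p W|_N$ by $C(K/\max(T,|t|))^{9/8}$. The time integral of this is at most $CK^{-11/8}$. We now fix $\eta$ so that the accumulated power of $R$ is at most $K^\gamma$.

Finally, $E_{N+n}(W_{F^{f'}}-W_{F^f})\to0$ uniformly in $t$ as $f'\to f$ in $C^\infty(\Sp)$. By \eqref{decay}, we may therefore replace $f$ by a finite sum of spherical harmonics.
\end{proof}

\subsection{The Nonlinear Correction}
For $n=4$, the estimate \eqref{decay} loses a factor $K$ on integration in time, and Lemma \ref{random} does not pay for this. We combine Lemma \ref{KS} with Strichartz estimates instead.

\begin{lemma}\label{strich}
Let $V=\Box^{-1}\mathsf f$, $a=\int Y_{N+3n}(\mathsf f)\,dt$ and $e=\int\||\mathsf f|_{N+3n}\|_2\,dt$. Then
$$\int D_N(V)\,dt\lesssim K^{3/5}(ae)^{1/2}+K^{19/20}e .$$
\end{lemma}
\begin{proof}
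For $n\geq4$, a free wave with data in $\dot H^\sigma\times\dot H^{\sigma-1}$ lies in $L^{10/3}_tL^{10/3}_x$ if $\sigma=\frac{2n-3}{10}$, and in $L^2_tL^8_x$ if $\sigma=\frac{3n-4}8$ \cite{KT}. The first exponent $\sigma$ lies in $[\frac12,n]$ and the second in $[1,n]$. The fields $\Gamma$ include the translations, so Duhamel's formula gives, for $|I|\leq N+n+1$,
$$\|\Gamma^IV\|_{L^{10/3}L^{10/3}}\lesssim a,\qquad\|\Gamma^IV\|_{L^2L^8}+\|\p\Gamma^IV\|_{L^\infty L^2}\lesssim e .$$

By H\"older's inequality, $\|\Gamma^IV\|_{L^{5/2}L^{80/17}}\lesssim(ae)^{1/2}$. Lemma \ref{KS} with $q=\frac{80}{17}$ passes to $L^\infty_x$ with a factor $\la t/K\ra^{-51/80}$, whose $L^{5/3}_t$ norm is $CK^{3/5}$. So
$$\int\||V|_{N+1}\|_\infty\,dt\lesssim K^{3/5}(ae)^{1/2}.$$

In the same way $\|\p\Gamma^IV\|_{L^{20}L^{80/37}}\lesssim e$ for $|I|\leq N+n$. Lemma \ref{KS} and H\"older's inequality pass from $L^{80/37}_x$ to $L^8_x$ with a factor $\la t/K\ra^{-81/80}$, whose $L^{20/19}_t$ norm is $CK^{19/20}$. So
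$$\int\||\p V|_N\|_8\,dt\lesssim K^{19/20}e .$$
The lemma follows, since $\|\phi\|_\cM\lesssim\|\phi\|_{2n}\leq\|\phi\|_8+\|\phi\|_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{delay}]
Take $W$ from Lemma \ref{random} and define
$$V_0=0,\qquad V_{j+1}=\Box^{-1}\cN(W+V_j),\qquad0\leq j<70 .$$
Each step below loses a fixed number of derivatives. We apply Lemma \ref{random} with enough derivatives for all the steps, and omit the orders from the notation. We claim that
\begin{equation}\label{ind}
E(V_j)\lesssim K^{-\frac12+\gamma},\qquad\|\p\Gamma^IV_j\|_2\lesssim K^{-1+2\gamma},\qquad\int D(V_j)\,dt\lesssim K^{-3\gamma}.
\end{equation}

Suppose this holds for $V=V_j$, and let $\mathsf f=\cN(W+V)$. By \eqref{N1} and \eqref{N2},
$$a=\int Y(\mathsf f)\,dt\lesssim\int\Big(D(W)+\big(D(W)+D(V)\big)E(V)\Big)dt\lesssim K^{-\frac12+\gamma}.$$
Pointwise, $\Gamma^I\mathsf f$ is bounded by a sum of terms of the forms
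$$|\Gamma^{I_1}W|\,|\p\Gamma^{I_2}(W+V)|,\qquad|\Gamma^{I_1}V|\,|\p\Gamma^{I_2}W|,\qquad|\Gamma^{I_1}V|\,|\p\Gamma^{I_2}V| .$$
We estimate them in $L^1L^2$. The first and third are products of a function in $L^1L^\infty$ and one in $L^\infty L^2$. The second is a product of a function in $L^\infty\dot H^{1/2}$ and one in $L^1\cM$. This gives
$$e\lesssim K^{-1+\gamma}+K^{-1+2\gamma}+K^{-3\gamma}K^{-1+2\gamma}\lesssim K^{-1+2\gamma}.$$
The first two bounds in \eqref{ind} for $V_{j+1}$ follow from \eqref{duh} and the energy estimate. The third follows from Lemma \ref{strich}, because
$$K^{3/5}(ae)^{1/2}\lesssim K^{-0.135},\qquad K^{19/20}e\lesssim K^{-0.03}.$$
This proves \eqref{ind}.

By \eqref{N2} and \eqref{ind}, each difference $V_{j+1}-V_j$ is smaller than the preceding one by a factor $K^{-3\gamma}$ in the norm $\sup_tE$. Put $\bar h=W+V_{70}$. Then $P(\bar h)=\cN(W+V_{69})-\cN(W+V_{70})$, so
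$$\int Y(P(\bar h))\,dt\lesssim K^{-2}.$$
Also $D(\bar h)$ and its time integral are bounded, and $|\Gamma^I\bar h|\lesssim K^{-\frac12+\gamma}$.

For fixed $K$, \eqref{decay}, \eqref{duh} and \eqref{N1} show that the norms of all higher orders are finite, and that $E(V_{70})\to0$ as $t\to+\infty$. For large $K$, Proposition \ref{correct} gives a dispersive solution $h=\bar h+w$ with radiation field $F^f$ and $\|h\|_{C^k}\lesssim K^{-\frac12+\gamma}$.
\end{proof}

\section{Gravitational Lens}

In this section $K=1$. For $L\in\cS$ let $H=W_L$. We write $H_{\omega\omega}=H_{ij}\omega^i\omega^j$ and define
$$\tau_L(\omega)=\frac12\int_0^\infty H_{\omega\omega}(s,s\omega)\,ds .$$
The integral converges since $H=O(\varrho^{-\beta})$. It is the first order delay, in the metric $m+H$, of the light ray that leaves the origin in the direction $\omega$.

\subsection{The Delay Function}

\begin{lemma}\label{onto}
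Every finite sum of spherical harmonics of degrees at least $2$ equals $\tau_L$ for some $L\in\cS$. If $n$ is even, $L$ can be taken with support in $1\leq u\leq2$.
\end{lemma}
\begin{proof}
By linearity it suffices to consider one harmonic $\mathsf Y$ of degree $\ell\geq2$. Take $L=\lambda(u)\mathsf T(\omega)$, where $\mathsf T$ is the trace-free part of the Hessian $\nabla^2\mathsf Y$ and $\lambda\in C_c^\infty(\R)$. By \eqref{free},
$$\tau_L(\omega)=c_\lambda\int_\Sp\frac{\mathsf T(\theta)(\omega,\omega)}{1-\theta\cdot\omega}\,d\theta,\qquad c_\lambda=\frac12(2\pi)^{-\alpha}\big((-\p_u)^{\alpha-1}\lambda\big)(0).$$
The integrand is bounded, because $\mathsf T(\theta)\theta=0$. For odd $n$, let $\lambda=u^{\alpha-1}$ near $0$. For even $n$, let $\lambda$ be a nonnegative bump in $[1,2]$; then $c_\lambda$ is a nonzero multiple of $\int u^{-\alpha}\lambda\,du$. In both cases $c_\lambda\neq0$.

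Put $\sigma=\theta\cdot\omega$ and
$$\phi(\sigma)=(1-\sigma)\log(1-\sigma)=-\sigma+\sum_{j\geq2}\frac{\sigma^j}{j(j-1)} .$$
As a function of $\theta$, $\phi$ belongs to $H^2(\Sp)$. The Hessian of $\sigma$ is pure trace and $\phi''=1/(1-\sigma)$, so the integrand above is $\la\mathsf T,\nabla^2\phi\ra$. With $\nu_\ell=\ell(\ell+n-2)$, Bochner's formula gives
$$\int_\Sp\la\mathsf T,\nabla^2\phi\ra\,d\theta=\frac{n-2}{n-1}\,\nu_\ell(\nu_\ell-n+1)\int_\Sp\mathsf Y\phi\,d\theta .$$
The factor in front is positive for $\ell\geq2$.

By the formulas of Funk--Hecke and Rodrigues, $\int\mathsf Y\sigma^jd\theta=c_{j\ell}\mathsf Y(\omega)$, where $c_{j\ell}>0$ if $j-\ell$ is even and nonnegative, and $c_{j\ell}=0$ otherwise. So $\int\mathsf Y\phi\,d\theta$ is a positive multiple of $\mathsf Y(\omega)$, and $\tau_L$ is a nonzero multiple of $\mathsf Y$.
\end{proof}

\subsection{Superposition with a Long Wave}

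\begin{proposition}\label{lens}
Let $h_0$ be a dispersive solution with radiation field $F_0\in\cS$ and $|h_0|\leq\epsilon_0/4$. Let $L\in\cS$ and $k\in\mathbb N$. For all large $\Lambda$,
$$F_0\big(u-\tau_L(\omega),\omega\big)+\Lambda^{\alpha-1}L(u/\Lambda,\omega)$$
is the radiation field of a dispersive solution $h_\Lambda$. Moreover $h_\Lambda\to h_0$ in $C^k(\R^{1+n})$ as $\Lambda\to\infty$.
\end{proposition}
\begin{proof}
Fix $N\geq2n+6+k$. Constants may depend on $h_0$, $L$ and $N$, but not on $\Lambda$.

\emph{Step 1: the long wave.} Apply Proposition \ref{correct}, at a sufficiently high order, to $\Lambda^{-1}H$. By \eqref{N1} we obtain a dispersive solution that differs from $\Lambda^{-1}H$ by at most $C\Lambda^{-2}$ in the energy norm of that order. Let $\mathsf k(z)$ be its value at $z/\Lambda$. By scale invariance, $\mathsf k$ is a dispersive solution with radiation field $\Lambda^{\alpha-1}L(u/\Lambda,\omega)$. Put $\mathsf k_1(z)=\Lambda^{-1}H(z/\Lambda)$. Then \eqref{decay} gives
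\begin{equation}\label{long}
\mathsf k=O\big(\Lambda^{-1}\la t/\Lambda\ra^{-\beta}\big),\qquad\mathsf k-\mathsf k_1=O\big(\Lambda^{-2}\la t/\Lambda\ra^{-\beta}\big).
\end{equation}

Call a function $\kappa$ \emph{weak} if
$$\int\big(\||\kappa|_{N+1}\|_{2n}+\||\kappa|_{N+1}\|_\infty\big)dt\lesssim\Lambda^{-1/2}.$$
The product of a weak function and an $O(1)$ function is weak. By \eqref{decay} and scaling, $\p\mathsf k$ and $\p\mathsf k_1$ are weak. So is any function that is $O(\varrho^{-1}(\Lambda+\varrho)^{-1})$, since its $L^{2n}$ norm is at most $C\la t\ra^{-1/2}(\Lambda+|t|)^{-1}$.

\emph{Step 2: the delayed solution.} Define
$$\psi_\pm(r\omega)=\pm\frac12\int_0^rH_{\omega\omega}(\pm s,s\omega)\,ds .$$
These functions, and their derivatives by $r\p_r$ and $\Omega_{ij}$, are bounded by $C\min(1,r)$. Let $\chi_\pm$ be symbols of order zero, supported in $\{r\geq1,\ \frac14\leq\pm t/r\leq4\}$ and equal to $1$ on $\{r\geq2,\ \frac12\leq\pm t/r\leq2\}$. Put $\varphi=\sum_\pm\chi_\pm\psi_\pm(x/\Lambda)$. Then
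\begin{equation}\label{phi}
\varphi=O(\min(1,\varrho/\Lambda)),\qquad\p\varphi=O\big((\Lambda+\varrho)^{-1}\big),\qquad\p^2\varphi=O\big(\varrho^{-1}(\Lambda+\varrho)^{-1}\big).
\end{equation}
In particular $\p^2\varphi$ is weak. Set
$$\Phi(t,x)=(t-\varphi,x),\qquad\tilde h=h_0\circ\Phi,\qquad\bar h=\mathsf k+\tilde h .$$

By the chain rule, $Z^I\tilde h$ equals $(Z^Ih_0)\circ\Phi$ plus terms $O(1)(\p Z^{I'}h_0)\circ\Phi$. Since $\varphi$ is bounded, the Sobolev inequality in $t$ shows that $\tilde h$ satisfies \eqref{class} uniformly in $\Lambda$. By \eqref{decay} and \eqref{long}, $D_{N+1}(\bar h)$ and its time integral are therefore bounded uniformly. Also $O(\Lambda^{-1})\p\tilde h$ is weak. By \eqref{phi}, $\tilde h-h_0=O(\Lambda^{-1})$.

We check the radiation field of $\tilde h$. For $h_0$, the expression inside the norm in \eqref{rad} tends to zero in $L^2$, and its time derivative is bounded in $L^2$ for large $t$. By the Sobolev inequality in $t$, its composition with $\Phi$ also tends to zero in $L^2$. Moreover $\p\varphi\to0$, and $\varphi\to\tau_L(\omega)$ as $t\to+\infty$ with $u$ bounded. So $\tilde h$ satisfies \eqref{rad} with the radiation field $F_0(u-\tau_L,\omega)$.

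\emph{Step 3: the error.} We show that
\begin{equation}\label{err}
\int Y_N(P(\bar h))\,dt\lesssim\Lambda^{-1/2}.
\end{equation}
By H\"older's inequality and the embedding $L^{2n/(n+1)}\subset\dot H^{-1/2}$, the following sources satisfy this bound when $\kappa$ is weak:
\begin{equation}\label{good}
\kappa\,\p\tilde h,\qquad\kappa\,Z\p\tilde h,\qquad\kappa\,\tilde h\,\p\mathsf k,\qquad\p(\kappa\tilde h).
\end{equation}

We have $(\p_c\phi)\circ\Phi=\mathsf J_c^a\p_a(\phi\circ\Phi)$, where
$$\mathsf J_c^a=\delta_c^a+\frac{\p_c\varphi}{1-\p_t\varphi}\,\delta_0^a .$$
Subtract from $P(\bar h)$ the vanishing quantities $P(\mathsf k)$ and $P(h_0)\circ\Phi$, all written in non-divergence form. This gives
$$P(\bar h)=B^{ab}\p_a\p_b\tilde h+\big(g^{ab}(\bar h)-g^{ab}(\mathsf k)\big)\p_a\p_b\mathsf k+\mathcal R,\qquad B^{ab}=g^{ab}(\bar h)-g^{cd}(\tilde h)\mathsf J_c^a\mathsf J_d^b .$$
Here $\mathcal R$ is a sum of $O(1)$ multiples of
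$$\p^2\varphi\,\p\tilde h,\qquad\p\mathsf k\,\p\tilde h,\qquad\tilde h\,\p\mathsf k\,\p\mathsf k,\qquad\mathsf k\,\p\tilde h\,\p\tilde h,\qquad\p\varphi\,\p\tilde h\,\p\tilde h .$$
All of these are of the form \eqref{good}. So is the middle term of $P(\bar h)$, after one derivative is moved from $\p_a\p_b\mathsf k$ to the outside.

Write $B=B_1+B_2$, where indices are raised with $m$ and
$$B_1^{ab}=-\mathsf k_1^{ab}-\p^a\varphi\,\delta_0^b-\p^b\varphi\,\delta_0^a .$$
The remainder $B_2$ consists of $\mathsf k_1-\mathsf k$ and of products of one of $\mathsf k,\p\varphi$ with one of $\mathsf k,\p\varphi,\tilde h$. The coefficients of these products are smooth functions of $\mathsf k,\p\varphi,\tilde h$. By \eqref{long} and \eqref{phi}, $\int\||B_2|_{N+1}\|_\infty dt\lesssim\Lambda^{-1}$, and $\p B_2$ is weak. So the source
$$B_2^{ab}\p_a\p_b\tilde h=\p_a(B_2^{ab}\p_b\tilde h)-\p_aB_2^{ab}\,\p_b\tilde h$$
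satisfies the bound in \eqref{err}.

It remains to treat $B_1$, which is only $O((\Lambda+\varrho)^{-1})$. Let $\tilde\chi_\pm$ be symbols of order zero, supported where $\chi_\pm=1$ and equal to $1$ on $\{r\geq3,\ \frac23\leq\pm t/r\leq\frac32\}$. By \eqref{null},
$$B_1^{ab}\p_a\p_b\tilde h=\sum_\pm\tilde\chi_\pm B_1(du_\pm,du_\pm)\,\p_t^2\tilde h+O\big(\varrho^{-1}(\Lambda+\varrho)^{-1}\big)Z\p\tilde h .$$
The last term is of the form \eqref{good}. On the support of $\tilde\chi_\pm$, the definition of $\varphi$ gives
\begin{align*}
B_1(du_\pm,du_\pm)&=-(\mathsf k_1)_{\omega\omega}+2(\p_t\pm\p_r)\varphi\\
&=\Lambda^{-1}\Big(H_{\omega\omega}\big(\pm\tfrac r\Lambda,\tfrac x\Lambda\big)-H_{\omega\omega}\big(\tfrac t\Lambda,\tfrac x\Lambda\big)\Big),
\end{align*}
which vanishes on the light cone. Thus $\tilde\chi_\pm B_1(du_\pm,du_\pm)=-u_\pm\kappa_\pm$, where
$$\kappa_\pm=\tilde\chi_\pm\Lambda^{-2}\int_0^1(\p_tH)_{\omega\omega}\Big(\frac{\pm r+su_\pm}\Lambda,\frac x\Lambda\Big)ds .$$

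In the coordinates $(u_\pm,r,\omega)$, the fields $Z$ are equivalent on this region to $\p_{u_\pm}$, $u_\pm\p_{u_\pm}$, $r\p_r$ and $\Omega_{ij}$. The last three commute with the substitution $u_\pm\mapsto su_\pm$ and with dilations, and the first only gains a factor $s/\Lambda$. So \eqref{KS1}, applied to $\p_tH$ and its derivatives, gives
$$\kappa_\pm=O\big(\Lambda^{-2}\la t/\Lambda\ra^{-\alpha}\la u_\pm/\Lambda\ra^{-1/2}\big).$$
On the support of $\tilde\chi_\pm$ the $L^{2n}$ norm of this bound is at most $C\Lambda^{-3/2}\la t/\Lambda\ra^{-\beta}$. Hence $\kappa_\pm$ is weak. By \eqref{null}, $u_\pm\p_t^2\tilde h=O(1)Z\p\tilde h$, so this term too is of the form \eqref{good}. This proves \eqref{err}.

\emph{Step 4: conclusion.} For fixed $\Lambda$ the same argument, with constants depending on $\Lambda$, shows that the norms of all higher orders are finite. For large $\Lambda$, Proposition \ref{correct} gives $h_\Lambda=\mathsf k+\tilde h+w$ with $E_N(w)\lesssim\Lambda^{-1/2}$. Its radiation field is the sum of those of $\mathsf k$ and $\tilde h$, and $\|h_\Lambda-h_0\|_{C^k}\lesssim\Lambda^{-1/2}$.
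\end{proof}

\section{Nonlinear M\o ller Wave Operator}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\epsilon\leq\epsilon_0/2$. We first remove $M$ moments of $F$. Choose $\phi_0,\dots,\phi_{M-1}\in C_c^\infty((1,2))$ with $\int u^i\phi_j\,du=\delta_{ij}$ for $0\leq i,j<M$, and put
$$G_1(u,\omega)=-\sum_{j<M}\lambda^{-j-1}\phi_j(u/\lambda)\int u'^jF(u',\omega)\,du' .$$
Then $G_1\in\cS$ is supported in $u\geq\lambda$, and $\|\nabla^lG_1\|_s\lesssim\lambda^{-\frac12-s}$. Fix $\lambda>u_1$ so large that $G_1$ satisfies the required bound with $\epsilon/2$. The first $M$ moments of $F_1=F+G_1$ vanish, so $F_1\in\p_u^M\cS$.

Proposition \ref{delay} gives a finite sum $f$ of spherical harmonics and a dispersive solution $h_0$ with radiation field $F_1^f$ and $\|h_0\|_{C^k}\leq\epsilon/2$. Translating $h_0$ by $(t_0,x_0)$ preserves \eqref{class} and replaces $f$ by $f+t_0-x_0\cdot\omega$. So we may assume that $f$ contains no harmonics of degree $0$ or $1$.

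By Lemma \ref{onto} there is $L\in\cS$ with $\tau_L=-f$. Proposition \ref{lens} gives, for large $\Lambda$, a dispersive solution $h$ with $\|h\|_{C^k}\leq\epsilon$ and radiation field
$$F_1+L_\Lambda,\qquad L_\Lambda(u,\omega)=\Lambda^{\alpha-1}L(u/\Lambda,\omega).$$
We have
$$\|\nabla^lL_\Lambda\|_s=\Lambda^{\frac n2-1-s}\|\nabla^lL\|_s,$$
which tends to zero uniformly for $s\in[s_0,s_1]$, since $s_0>\frac n2-1$. So $G=G_1+L_\Lambda$ is as required when $\Lambda$ is large. For even $n$ we take $L$ supported in $1\leq u\leq2$ and $\Lambda>u_1$. Then $G$ vanishes for $u\leq u_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{window}]
Extend the given tensor to an element of $\cS$, and apply Theorem \ref{main} and Proposition \ref{prop.geom}.
\end{proof}

\begin{remark}
For odd $n$ the constant $c_\lambda$ in Lemma \ref{onto} is a derivative of $\lambda$ at $0$, in accordance with Huygens' principle. The lens then cannot vanish near $u=0$. On a given bounded interval the perturbation constructed above has the form $u^{(n-3)/2}\mathsf T(\omega)$. It is small in the homogeneous norms of Theorem \ref{main}, but not pointwise. So for odd $n$ the proof of Theorem \ref{window} prescribes $\p_u^{(n-1)/2}F$ exactly, rather than $F$.
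\end{remark}

\begin{thebibliography}{99}
\bibitem{BK} N. Burq and J. Krieger, \emph{Randomization improved Strichartz estimates and global well-posedness for supercritical data}, arXiv:1902.06987.
\bibitem{BT} N. Burq and N. Tzvetkov, \emph{Random data Cauchy theory for supercritical wave equations I}, Invent. Math. 173 (2008).
\bibitem{CB} Y. Choquet-Bruhat, \emph{Th\'eor\`eme d'existence pour certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math. 88 (1952).
\bibitem{CCL} Y. Choquet-Bruhat, P. T. Chru\'sciel and J. Loizelet, \emph{Global solutions of the Einstein--Maxwell equations in higher dimensions}, Class. Quantum Grav. 23 (2006).
\bibitem{Ch} D. Christodoulou, \emph{The Formation of Black Holes in General Relativity}, EMS, 2009.
\bibitem{CK} D. Christodoulou and S. Klainerman, \emph{The Global Nonlinear Stability of the Minkowski Space}, Princeton, 1993.
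\bibitem{Fr} F. G. Friedlander, \emph{Radiation fields and hyperbolic scattering theory}, Math. Proc. Cambridge Philos. Soc. 88 (1980).
\bibitem{Hoe} W. Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963).
\bibitem{HIW} S. Hollands, A. Ishibashi and R. M. Wald, \emph{BMS supertranslations and memory in four and higher dimensions}, arXiv:1612.03290.
\bibitem{Ho} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.
\bibitem{KK} I. Kadar and L. Kehrberger, \emph{Scattering, polyhomogeneity and asymptotics for quasilinear wave equations from past to future null infinity}, arXiv:2501.09814.
\bibitem{KLPS} D. Kapec, V. Lysov, S. Pasterski and A. Strominger, \emph{Higher-dimensional supertranslations and Weinberg's soft graviton theorem}, arXiv:1502.07644.
\bibitem{Ka} Y. Kato et al., \emph{Random phasing of high-power lasers for uniform target acceleration and plasma-instability suppression}, Phys. Rev. Lett. 53 (1984).
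\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{Kl} S. Klainerman, \emph{Remarks on the global Sobolev inequalities in the Minkowski space $\R^{n+1}$}, Comm. Pure Appl. Math. 40 (1987).
\bibitem{KN} C. N. Kozameh and E. T. Newman, \emph{Theory of light cone cuts of null infinity}, J. Math. Phys. 24 (1983).
\bibitem{LP} P. D. Lax and R. S. Phillips, \emph{Scattering Theory}, revised edition, Academic Press, 1989.
\bibitem{LR} H. Lindblad and I. Rodnianski, \emph{The global stability of Minkowski space-time in harmonic gauge}, Ann. of Math. 171 (2010).
\bibitem{LS} H. Lindblad and V. Schlue, \emph{Scattering from infinity for semilinear wave equations satisfying the null condition or the weak null condition}, arXiv:1711.00822.
\bibitem{LO} J. Luk and S.-J. Oh, \emph{Global nonlinear stability of large dispersive solutions to the Einstein equations}, arXiv:2108.13379.
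\bibitem{LOY} J. Luk, S.-J. Oh and S. Yang, \emph{Solutions to the Einstein-scalar-field system in spherical symmetry with large bounded variation norms}, Ann. PDE 4 (2018).
\bibitem{MPY} S. Miao, L. Pei and P. Yu, \emph{On classical global solutions of nonlinear wave equations with large data}, arXiv:1407.4492.
\bibitem{Sh} D. Shen, \emph{Global stability of Minkowski spacetime with borderline decay}, arXiv:2611.36865.
\bibitem{SZ} A. Strominger and A. Zhiboedov, \emph{Gravitational memory, BMS supertranslations and soft theorems}, arXiv:1411.5745.
\bibitem{Wa} F. Wang, \emph{Radiation field for Einstein vacuum equations with spacial dimension $n\geq4$}, arXiv:1304.0407.
\end{thebibliography}

\end{document}
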